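\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,booktabs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\calF}{\mathcal F}
\newcommand{\calB}{\mathcal B}
\newcommand{\calT}{\mathcal T}
\newcommand{\calD}{\mathcal D}
\newcommand{\ceil}[1]{\left\lceil{#1}\right\rceil}
\newcommand{\floor}[1]{\left\lfloor{#1}\right\rfloor}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\key}{key}

\title{Linear-size induced universal graphs\\ for planar and minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every proper minor-closed family of graphs we construct a graph with $O(n)$ vertices in which all $n$-vertex members of the family occur as induced subgraphs. Equivalently, the family has adjacency labels of $\log_2 n+O(1)$ bits, which is optimal. This extends the theorem of Alstrup, Dahlgaard and Knudsen from forests to all graphs with an excluded minor, and answers the open question for planar graphs.

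The best previous second order terms, due to Rotbart (2026), were $O(\log\log^* n)$ for bounded treewidth, $O(\log\log n)$ for planar graphs, and $O(\sqrt{\log n\log\log n})$ for minor-closed families in general. Along the way we obtain labels of $\log_2 n+O(\log\log n)$ bits for every hereditary family with strongly sublinear separators.
\end{abstract}

\section{Introduction}
Suppose that each vertex of a graph keeps a short bit string, its \emph{label}, and that we must tell whether two vertices are adjacent by looking only at their labels. A rule that achieves this for all graphs in a family is an \emph{adjacency labeling scheme}~\cite{KNR92}, and its \emph{size} is the length of the longest label. For example, the edges of an $n$-vertex planar graph can be oriented with outdegree at most three. If every vertex stores its own number and those of its out-neighbors, we get a scheme of size $4\ceil{\log n}$.\footnote{All logarithms are binary.}

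The question can also be asked in terms of graphs. A graph is \emph{induced-universal} for a family $\calF$ if every member of $\calF$ is isomorphic to one of its induced subgraphs.

\begin{theorem}[\cite{KNR92}]\label{thm:knr}
A family has an induced-universal graph with at most $2^p$ vertices exactly when it has a labeling scheme that gives the vertices of each graph distinct $p$-bit labels.
\end{theorem}

Such a graph needs at least $n$ vertices if the members of $\calF$ have $n$ vertices, and the basic problem is to decide when $O(n)$ suffice. For forests, Chung~\cite{Chung90} obtained $O(n\log n)$, Alstrup and Rauhe~\cite{AR02} obtained $n2^{O(\log^*n)}$, and Alstrup, Dahlgaard and Knudsen~\cite{ADK} reached $O(n)$. A linear bound for planar graphs of bounded degree follows from Capalbo's universal graphs~\cite{Capalbo} and a reduction in~\cite{Chung90}.

Without a degree bound, a linear bound has not been known even for treewidth two. Gavoille and Labourel~\cite{GL07} gave labels of $\log n+O(\log\log n)$ bits for bounded treewidth and $(2+o(1))\log n$ bits for proper minor-closed families. For planar graphs the leading constant was lowered to $4/3$ in~\cite{BGP} and to $1$ by Dujmovi\'c, Esperet, Gavoille, Joret, Micek and Morin~\cite{DEGJMM}, whose second order term was improved in~\cite{GJ22}. Dujmovi\'c, Gavoille, Joret, Micek, Morin and Wood~\cite{DGJMMW,DGJMMW2} recently obtained $\log n+O((\log n)^{3/4})$ bits for every proper minor-closed family. The current best bounds are due to Rotbart~\cite{RotTW,RotB} and are listed in Table~\ref{tab:results}.

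\begin{table}[htbp]
\centering
\begin{tabular}{l|c|c}
\toprule
\bf Graph family & \bf Vertices & \bf Reference\\
\midrule
Forests & $O(n)$ & \cite{ADK}\\
Planar, bounded degree & $O(n)$ & \cite{Capalbo,Chung90}\\
Bounded treewidth & $n(\log^*n)^{O(1)}$ & \cite{RotTW}\\
Planar, bounded genus & $n(\log n)^{O(1)}$ & \cite{RotB}\\
Proper minor-closed & $n2^{O(\sqrt{\log n\log\log n})}$ & \cite{RotB}\\
\midrule
Proper minor-closed & $O(n)$ & Theorem~\ref{thm:main}\\
Strongly sublinear separators & $n(\log n)^{O(1)}$ & Theorem~\ref{thm:sep}\\
\bottomrule
\end{tabular}
\caption{Upper bounds for induced-universal graphs.}
\label{tab:results}
\end{table}

Whether $\log n+O(1)$ bits suffice for planar graphs is stated as an open problem in~\cite{RotB}. We prove that they suffice whenever a minor is excluded.

\begin{theorem}\label{thm:main}
For every fixed $t$, the $n$-vertex graphs with no $K_t$ minor have an induced-universal graph with $O(n)$ vertices. Equivalently, they have an adjacency labeling scheme with distinct labels of $\log n+O(1)$ bits.
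\end{theorem}

The decoder need not be told $n$. The additive constant cannot be removed, since planar graphs already need $10.52n-o(n)$ vertices~\cite{GJ25}. Our constant is very large, and we do not obtain the bound $\log n+O(k)$ for treewidth $k$ that is asked for in~\cite{GL07}. Unlike~\cite{ADK}, we make no claim about encoding or decoding time.

\subsection{Graphs with bounded thickness}
A graph has \emph{thickness} at most $r$ if it is the union of $r$ planar graphs. As in Chung's reduction~\cite{Chung90}, we can label it by concatenating $r$ planar labels. On the other hand, unions of $r$ forests already need $\Omega(n^r)$ vertices~\cite{AR02}. So the bound of~\cite{ADK} for arboricity extends to thickness.

\begin{corollary}
For fixed $r$, the smallest induced-universal graph for the $n$-vertex graphs of thickness at most $r$ has $\Theta(n^r)$ vertices.
\end{corollary}

\subsection{Families with small separators}
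A family is \emph{hereditary} if it is closed under taking induced subgraphs. It has \emph{strongly sublinear separators} if, for some $\varepsilon>0$, every $m$-vertex member has $O(m^{1-\varepsilon})$ vertices whose removal leaves components with at most $2m/3$ vertices. The first step of our proof needs nothing more.

\begin{theorem}\label{thm:sep}
Every hereditary family with strongly sublinear separators has an adjacency labeling scheme of size $\log n+O(\log\log n)$.
\end{theorem}

This covers the families for which~\cite{RotB} proves the same bound, including $k$-planar graphs. We know of no earlier bound of $(1+o(1))\log n$ in this generality.

\subsection{Techniques and their origins}
The schemes of~\cite{DEGJMM,GJ22,DGJMMW,RotB} rest on product structure theorems. We use separators and discrepancy instead, to give the vertices addresses that differ in few positions between neighbors. These addresses then guide a recursive packing of the edges whose relative losses have a bounded sum.

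Several ingredients have appeared before. From~\cite{ADK} we take the principle that rare vertices pay for extra information with shorter identifiers, and the use of rounded tables whose precision grows with the scale. Identifying neighbors by prefixes of a string, with short corrections, is central in~\cite{GL07,DEGJMM}. Rotbart~\cite{RotTW} lets each vertex own a bounded number of intervals and locates them by hashing with few choices~\cite{FPSS}; Lemma~\ref{lem:layout} uses the same device. Lemma~\ref{lem:wsep} follows the argument of Plotkin, Rao and Smith~\cite{PRS}, of which Dvo\v r\'ak~\cite{Dvo1,Dvo2} has given weighted versions.

\section{Preliminaries}
We write $[p]=\{1,\dots,p\}$, and $w(A)=\sum_{y\in A}w(y)$ for a function $w$ and a set $A$.

\paragraph{Descriptions}
An object is \emph{described} by $p$ bits if it can be recovered from a string of at most $p$ bits by a rule that does not depend on the input graph. The rule may depend on the family and on $n$. When strings are concatenated, recording the length of a $p$-bit string costs $O(\log p)$ bits~\cite{Elias}, which our estimates absorb.

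\paragraph{Minors and separators}
For fixed $t$ there is an integer $d\ge2$ such that every $m$-vertex graph with no $K_t$ minor has at most $dm$ edges~\cite{Mader}. Such a graph has separators of size $O(\sqrt m)$~\cite{AST}. Applying them recursively, we can delete $O(m/\sqrt r)$ vertices and leave components with at most $r$ vertices, for any $r\ge1$.

A \emph{depth-$r$ minor} is a minor whose branch sets have radius at most $r$. For a positive integer $b$, call a graph \emph{$b$-sparse} if it has no $K_p$ as a depth-$r$ minor whenever $r\ge0$ and $p\ge(r+2)^b$. Dvo\v r\'ak and Norin~\cite{DN} proved that, in a hereditary family with strongly sublinear separators, the average degree of depth-$r$ minors is bounded by a polynomial in $r$. Its members therefore have bounded degeneracy and are $b$-sparse for a constant $b$.

\paragraph{Weak reachability}
Fix a linear order of the vertices of a graph. A vertex $y$ is \emph{weakly $\rho$-reachable} from $z$ if some path from $z$ to $y$ with at most $\rho$ edges contains no vertex earlier than $y$. In particular $z$ is weakly reachable from itself. For fixed $t$ there is a constant $c$ such that every graph with no $K_t$ minor has an order in which at most $c$ vertices are weakly $2$-reachable from any vertex~\cite{HOQRS}.

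\begin{definition}
A \emph{$(b,c)$-system} is a finite set $X$ with a set $R(z)\subseteq X$ for each $z\in X$, such that $z\in R(z)$, $|R(z)|\le c$, and the graph $H$ on $X$ formed by making each $R(z)$ a clique is $b$-sparse.
\end{definition}

\begin{lemma}\label{lem:system}
Let $\calF$ be hereditary with strongly sublinear separators, let $G\in\calF$ be ordered, and let $\rho\in\{1,2\}$. Let $R(z)$ be the set of vertices weakly $\rho$-reachable from $z$, and suppose that $|R(z)|\le c$ for all $z$. Then $(V(G),R)$ is a $(b,c)$-system, where $b$ depends only on $\calF$ and $c$.
\end{lemma}
\begin{proof}
Form $G'$ by replacing each vertex with a clique of $c$ copies and each edge with a complete bipartite graph. An $m$-vertex induced subgraph of $G'$ projects onto at most $m$ vertices of $G$. A bounded number of separators break this projection into components with at most $m/(2c)$ vertices. So the induced subgraphs of the graphs $G'$ have strongly sublinear separators.

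Give $y$ a branch set in $G'$ containing one copy of each $z$ with $y\in R(z)$, using different copies for different $y$. It has radius at most $2$, since $y$ is weakly reachable from every vertex of a witnessing path. Two members of $R(z)$ have adjacent branch sets. Thus a depth-$r$ minor of $H$ is a depth-$(5r+2)$ minor of $G'$, and we apply~\cite{DN}.
\end{proof}

\paragraph{Discrepancy}
We use the Beck--Fiala theorem~\cite{BF} in its vector form: if every column of a real matrix has $\ell_1$-norm at most $B$, then the columns can be multiplied by signs so that every row sum has absolute value at most $2B$.

\section{A simple scheme for graphs with small separators}\label{sec:simple}
We begin with Theorem~\ref{thm:sep}. The two lemmas behind it are stated in the generality needed in Section~\ref{sec:optimal}. Fix a $(b,c)$-system $(X,R)$ and integers $2\le\ell\le\Lambda$. Hidden constants in the lemmas depend only on $b$ and $c$.

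\paragraph{Weights}
Each element $z$ will get a \emph{budget} $a(z)\ge1$. The budgets determine the \emph{weight}, \emph{capped weight} and \emph{height} of an element $y$:
\[
w(y)=\sum_{z:\,y\in R(z)}a(z),\qquad \bar w(y)=\min\{w(y),2^\ell\},\qquad h(y)=\ceil{\log\bar w(y)}.
\]
We also put $\alpha(z)=\min\{\ell,\floor{\log a(z)}\}$. The address of $y$ will have $\ell-h(y)$ bits. Since $h(y)\ge\alpha(z)$ for all $y\in R(z)$, a large budget shortens every address that $z$ needs to know. The next lemma, proved in Section~\ref{sec:weights}, cuts the system at all scales and compensates $z$ each time $R(z)$ is cut.

\begin{lemma}\label{lem:weights}
Let $a^\circ:X\to[1,\infty)$ and $\omega\ge0$. Let $(Y_i,V_i)$ be finitely many pairs of subsets of $X$, called \emph{alarms}, such that each element lies in at most $c$ of the $Y_i$ and $c(\ell+c+1)\omega|V_i|\le2^\ell$ for all $i$. There are budgets $a\ge a^\circ$ and, for each $h\in[\ell]$, a partition $\Pi_h$ of $\{y:h(y)<h\}$ such that:
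\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item $w(X)\le c(\ell+c+1)a^\circ(X)$.
\item Every part of $\Pi_h$ has weight at most $\Lambda^{O(1)}2^h$.
\item Each $R(z)$ meets more than one part of $\Pi_h$ for at most $\log a(z)/\log\Lambda$ values of $h$.
\item If $w(Y_i)>2^\ell$, then $a(z)\ge\omega$ for all $z\in V_i$.
\end{enumerate}
\end{lemma}

\paragraph{Address assignment}
Given addresses $x(y)$ and $0\le h\le\ell$, let $\key(z,h)$ be the list that contains, for each $y\in R(z)$, the height $h(y)$ and the string $x(y)$ truncated to at most $\ell-h$ bits.

\begin{lemma}\label{lem:address}
Take budgets from Lemma~\ref{lem:weights}. Suppose we are given subsets of $X$, called \emph{groups}, each of capped weight at most $\Lambda2^\ell$, such that every element lies in at most $\Lambda$ groups. There are addresses $x(y)\in\{0,1\}^{\ell-h(y)}$ with the following properties, where $\Gamma=\Lambda^{O(1)}$.
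\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item In any group, the elements whose address begins with a given string of length $\ell-h$ have total capped weight at most $\Gamma2^h$. At most $2\Gamma$ elements of a group have the same address.
\item The list $\key(z,h)$ is described by
$\ell-\max\{h,\alpha(z)\}+O\bigl((1+\alpha(z)/\log\Lambda)\log\ell\bigr)$ bits.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h=\ell,\dots,1$ we choose one bit for each part of $\Pi_h$ and append it to the addresses of all its elements. Let $F_h$ be the largest of the totals in (A1) for strings of length $\ell-h$. Then $F_\ell\le\Lambda2^\ell$.

To choose the bits for $\Pi_h$, form a matrix with a column for each part and a row for each pair of a group and a string $\xi\in\{0,1\}^{\ell-h}$. An entry is the weight of the elements that lie in both the part and the group and whose address so far is $\xi$. By (W2), every column sum is at most $\Gamma'2^h$ with $\Gamma'=\Lambda^{O(1)}$. Using the Beck--Fiala signs as bits gives $F_{h-1}\le F_h/2+\Gamma'2^h$. Hence $F_h\le(\Lambda+2\ell\Gamma')2^h$ for all $h$. An element of height $h$ has capped weight more than $2^{h-1}$, which gives the second statement of (A1).

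For (A2), store the heights and a longest truncated address in the key. The latter has at most $\ell-\max\{h,\alpha(z)\}$ bits. For each other truncated address, list the positions where it differs from the stored one. If $\alpha(z)=\ell$, all these addresses are empty. Otherwise (W3) bounds the number of positions by $(\alpha(z)+1)/\log\Lambda$.
\end{proof}

\paragraph{The label}
Let $G$ be an $n$-vertex graph from a family as in Theorem~\ref{thm:sep}, with $n\ge4$. Order its vertices so that each has a bounded number of earlier neighbors, and let $R(z)$ consist of $z$ and these neighbors. This is a system by Lemma~\ref{lem:system}. Put $\ell=\ceil{\log n}$ and $\Lambda=\ell^K$ for a large constant $K$. Apply Lemma~\ref{lem:weights} with $a^\circ=1$ and no alarms. By (W1), we can apply Lemma~\ref{lem:address} with the single group $V(G)$.

Give vertices with the same address distinct numbers in $[2\Gamma]$. The \emph{id} of a vertex is its address together with its number. The label of $z$ consists of $\ell$, $\key(z,0)$, the numbers of the members of $R(z)$, and the position of $z$ in this list.

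\paragraph{Label size}
For large $K$, the term $O(\alpha(z)\log\ell/\log\Lambda)$ in (A2) is at most $\alpha(z)$. So the key takes $\ell+O(\log\ell)$ bits, and the rest takes $O(\log\ell)$ bits.

\paragraph{Decoding}
A label reveals the ids of a vertex and its earlier neighbors. Two distinct vertices are adjacent exactly when one of them lists the id of the other. This proves Theorem~\ref{thm:sep}.

\section{An optimal scheme for minor-free graphs}\label{sec:optimal}
We turn to Theorem~\ref{thm:main}. Fix $t\ge4$. Throughout this section $n$ is a large power of two, and $G$ is a graph with at most $n$ \emph{edges}, no isolated vertices and no $K_t$ minor. We give each vertex $u$ a set $D(u)\subseteq\{0,\dots,4n-1\}$, so that two vertices are adjacent exactly when their sets meet. All sets will come from one family of size $O(n)$ that does not depend on $G$.

The ground set is divided recursively into \emph{slots}, and the edges of $G$ are packed into the slots with little waste. A vertex can use a slot in two ways.
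\begin{itemize}
\item It may \emph{own} the slot, in which case it takes a standard subset of it. A vertex can own many slots, but they form few intervals.
\item In a few other slots it takes subsets that have to be described individually.
\end{itemize}
We cannot afford a separate address for each slot of the second kind. Lemma~\ref{lem:address} lets a vertex use the same address in all of them. Vertices that need several slots are rare, so they can be given large budgets, and the bits saved on this one address pay for everything else.

We first fix a hierarchy of separators. We then assign masses and types from the bottom up, and finally addresses and slots from the top down.

\subsection{Levels and bridges}
Let $c$ and $d$ be the constants for $K_t$-minor-free graphs from the preliminaries, and put $k=c+d$. Let $\lambda^*$ be sufficiently large in terms of $t$. Until the final count~\eqref{eq:count}, hidden constants depend on $t$ but not on $\lambda^*$.

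Put $\ell_J=\log(4n)$. Start from $\lceil\ell_J^{1/20}\rceil$ and apply $x\mapsto\lfloor\sqrt{\log x}\rfloor$ for as long as the result is at least $\lambda^*$. List the numbers obtained, including the first, as $\lambda_0<\dots<\lambda_J$; this defines $J$. As $n$ is large, $J\ge2$. Both $\lambda_0$ and $\lambda_1$ are bounded in terms of $\lambda^*$. Put $\ell_0=0$ and
\[
\ell_j=\lambda_j^{20},\quad s_j=2^{\lambda_j^{19}}\quad(0<j<J),\qquad\quad
N_j=2^{\ell_j},\quad \Theta_j=2^{\lambda_j^3},\quad\Lambda_j=2^{\lambda_j^5}\quad(0\le j\le J).
\]
We use the following relations freely:
\[
2^{\lambda_j^2}\le\lambda_{j+1}\le2^{2\lambda_j^2},\qquad \lambda_{j+1}\le\ell_{j+1}\le2^{40\lambda_j^2}.
\]
Thus $\lambda_{j+1}$ exceeds any fixed power of $\lambda_j$, and $\Theta_j$ exceeds any fixed power of $\ell_{j+1}$.

A \emph{bridge} of $S\subseteq V(G)$ is either a single edge with both ends in $S$, or the set of all edges incident with one component of $G-S$. The bridges partition $E(G)$. We write $V(C)$ for the set of ends of the edges of a bridge $C$.

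\begin{lemma}\label{lem:levels}
There are sets $V(G)=S_0\supseteq S_1\supseteq\dots\supseteq S_J=\emptyset$ such that, for $0<j<J$, we have $|S_j|\le n/s_j^{1/5}$, and every bridge of $S_j$ has at most $s_j$ edges and at most $d$ vertices in $S_{j+1}$.
\end{lemma}
\begin{proof}
We construct $S_j$ from $S_{j+1}$. Add all vertices of degree more than $\sqrt{s_j}$, and then $O(n/s_j^{1/4})$ vertices that leave components with at most $\sqrt{s_j}$ vertices. Now every bridge has at most $s_j$ edges.

Suppose that $p$ bridges have more than $d$ vertices in $S_{j+1}$. Contracting their components gives a minor with $p+|S_{j+1}|$ vertices and at least $(d+1)p$ edges, so $p\le d|S_{j+1}|$. Add all vertices of these bridges. They fall apart into single edges, and the other bridges are unchanged. The resulting set has size $O(s_j|S_{j+1}|+n/s_j^{1/4})$, which is at most $n/s_j^{1/5}$ by downward induction.
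\end{proof}

For $j<J$, let $\calB_j$ be the set of bridges of $S_j$, which we call \emph{level-$j$ bridges}. Let $\calB_J=\{E(G)\}$. Each level-$j$ bridge is contained in exactly one level-$(j+1)$ bridge.

For $j<J$ put $X_j=S_j\cup\calB_j$, so that $|X_j|\le3n$. Consider the bipartite graph on $X_j$ that joins each bridge $C$ to $V(C)\cap S_j$. It is a minor of a subdivision of $G$, and so has no $K_t$ minor. Order $X_j$ so that the set $R_j(z)$ of elements weakly $2$-reachable from $z$ always has size at most $c$. By Lemma~\ref{lem:system}, $(X_j,R_j)$ is a $(b,c)$-system with $b$ depending only on $t$.

\begin{definition}
For $C\in\calB_j$ with $j<J$, let $\up(C)$ consist of the vertices of $V(C)\cap S_j$ that precede $C$. Let $T(C)$ list the vertices of $\up(C)\cup(V(C)\cap S_{j+1})$ in order, and write $T(C)_i$ for the vertex at \emph{position} $i$. For the level-$J$ bridge both $\up(C)$ and $T(C)$ are empty.
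\end{definition}

The list $T(C)$ has length at most $k$ and begins with $\up(C)$. Clearly $\up(C)\subseteq R_j(C)$. For $u\in V(C)\cap S_j$, the paths from $u$ through $C$ show that
\begin{equation}\label{eq:reach}
R_j(u)\supseteq
\begin{cases}
\{y\in\up(C): y=u\text{ or $y$ precedes }u\}&\text{if }u\in\up(C),\\
\up(C)\cup\{C\}&\text{otherwise.}
\end{cases}
\end{equation}
For $C\in\calB_{j+1}$, let $Y(C)\subseteq X_j$ consist of the level-$j$ bridges contained in $C$ and the vertices of $(V(C)\cap S_j)\setminus\up(C)$. Every element of $X_j$ lies in at most $c$ of these sets. For a vertex of $S_{j+1}$ this follows from~\eqref{eq:reach} at level $j+1$, and any other element belongs to just one level-$(j+1)$ bridge.

\subsection{Mass assignment}
We define a \emph{mass} $m_j$ on $S_j\cup\calB_j$, which is the space that an element will take in the packing. We also declare each bridge \emph{ordinary} or \emph{special}; a special bridge will get a slot of its own. At level $0$, vertices have mass $0$, and all bridges are special and have mass $2$.

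Given $m_j$ with $j<J$, apply Lemma~\ref{lem:weights} to $(X_j,R_j)$ with $\ell=\ell_{j+1}$, $\Lambda=\Lambda_j$ and
\[
a^\circ(z)=
\begin{cases}
1+m_j(z)+s_{j+1}^{1/5}&\text{if }z\in S_{j+1},\\
1+m_j(z)&\text{otherwise.}
\end{cases}
\]
If $j+1<J$, we use the alarms $(Y(C),V(C)\cap S_{j+1})$ for $C\in\calB_{j+1}$, with $\log\omega=\lambda_j^2\lambda_{j+1}^{19}$. They satisfy the hypothesis, since $|V(C)|\le2s_{j+1}$ and $\ell=\lambda_{j+1}^{20}$. If $j+1=J$, we use no alarms. Denote the resulting functions by $a_j,w_j,\bar w_j,h_j,\alpha_j$. The \emph{load} of $y\in X_j$ is
\[
f_j(y)=
\begin{cases}
\bar w_j(y)/\Theta_j^2+\lambda_j^4m_j(y)&\text{if }y\in S_j,\\
\bar w_j(y)/\Theta_j^2&\text{if }y\in\calB_j.
\end{cases}
\]
A bridge $C\in\calB_{j+1}$ is special if $w_j(Y(C))>\Theta_jN_{j+1}$. Let $\mu(C)$ be the total $m_j$-mass of the level-$j$ bridges in $C$. We set $m_{j+1}(y)=f_j(y)$ for $y\in S_{j+1}$, and
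\[
m_{j+1}(C)=
\begin{cases}
2N_{j+1}&\text{if $C$ is special,}\\
(1+1/\lambda_j)\mu(C)+f_j(Y(C))&\text{if $C$ is ordinary.}
\end{cases}
\]
Every bridge has mass at least $2$. For $0<j<J$ and $u\in S_j$, the choice of $a^\circ$ and (W4) give
\begin{equation}\label{eq:budget}
\begin{aligned}
\alpha_{j-1}(u)&\ge\lambda_j^{19}/5-1&&\text{always,}\\
\alpha_{j-1}(u)&\ge\lambda_{j-1}^2\lambda_j^{19}&&\text{if $u$ is a vertex of a special level-$j$ bridge.}
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:mass}
For all $j$ we have $m_j(\calB_j)\le3n$, $m_j(S_j)\le n/\lambda_j^5$, and $m_j(y)\le N_j$ for $y\in S_j$. For $j<J$, an ordinary level-$j$ bridge has mass at most $N_j/\lambda_j$. The level-$J$ bridge is ordinary.
\end{lemma}
\begin{proof}
The claims hold at level $0$, where $m_0(\calB_0)\le2n$. Suppose they hold up to level $j<J$. Then $a^\circ(X_j)\le8n$, so (W1) gives
\[
w_j(X_j)=O(\ell_{j+1}n)\le\sqrt{\Theta_j}\,n.
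\]
If $j+1=J$, this shows that the level-$J$ bridge is ordinary. If $j+1<J$, then for $y\in S_{j+1}$ and ordinary $C\in\calB_{j+1}$ we have
\begin{align*}
m_{j+1}(y)&\le N_{j+1}/\Theta_j^2+\lambda_j^4N_j\le N_{j+1},\\
m_{j+1}(S_{j+1})&\le n/\Theta_j+\lambda_j^4N_j\,n/s_{j+1}^{1/5}\le n/\lambda_{j+1}^5,\\
m_{j+1}(C)&\le4s_{j+1}N_j+N_{j+1}/\Theta_j+2s_{j+1}\lambda_j^4N_j\le N_{j+1}/\lambda_{j+1}.
\end{align*}
In both cases every element lies in at most $c$ sets $Y(C)$. So the special level-$(j+1)$ bridges have total mass at most $2cn/\sqrt{\Theta_j}$, and $\sum_Cf_j(Y(C))\le c(n/\Theta_j+n/\lambda_j)$. Hence $m_{j+1}(\calB_{j+1})\le m_j(\calB_j)+O(n/\lambda_j)$. Adding these increments gives $m_{j+1}(\calB_{j+1})\le2n+O(n/\lambda_0)\le3n$.
\end{proof}

\subsection{Types and standard sets}
The owner of a slot knows very little about its contents. What it knows is a \emph{type}, which records the approximate proportions of the different kinds of bridges one level down.

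Let $\calT_0$ consist of a single type, shared by all level-$0$ bridges. A \emph{level-$j$ class} is a pair $\kappa=(\tau',\varphi)$, where $\tau'\in\calT_j$ and $\varphi$ is a partial injection from $[k]$ to $[k]$. Let $\chi_j$ be the number of these classes. Let $\calT_{j+1}$ be the set of nonnegative integer vectors $\tau=(\tau_\kappa)$, indexed by them, whose sum is at most $\lambda_j^3+\chi_j$. By induction $|\calT_j|\le\lambda_j$ and $\chi_j=O(\lambda_j)$, since these bounds imply
\[
|\calT_{j+1}|\le(2\lambda_j^3)^{O(\lambda_j)}\le2^{\lambda_j^2}\le\lambda_{j+1}.
\]

Let $C'\in\calB_j$ be contained in $C\in\calB_{j+1}$. The class of $C'$ is $(\tau',\varphi)$, where $\tau'$ is the type of $C'$, and $\varphi(i')=i$ exactly when $T(C')_{i'}=T(C)_i$. The type of $C$ is the vector $\tau\in\calT_{j+1}$ with
\[
\tau_\kappa=\ceil{\lambda_j^3\,\mu_\kappa(C)/\mu(C)},
\]
where $\mu_\kappa(C)$ is the total $m_j$-mass of the level-$j$ bridges of class $\kappa$ in $C$. In particular, $\tau_\kappa>0$ exactly when $C$ contains a bridge of class $\kappa$.

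Let $\Omega_j=\{0,\dots,N_j-1\}$ and $M_j=N_{j+1}/N_j$. We identify $\Omega_{j+1}$ with $\{0,\dots,M_j-1\}\times\Omega_j$ and call the first coordinate the \emph{slot}. Given $\tau\in\calT_{j+1}$, reserve for each class $\kappa$ with $\tau_\kappa>0$ a \emph{zone} of
\begin{equation}\label{eq:zone}
\ceil{\Bigl(\Bigl(1-\frac1{2\lambda_j}\Bigr)\tau_\kappa+1\Bigr)\frac{M_j}{\lambda_j^3}}
\end{equation}
consecutive slots. These numbers sum to at most $(1-1/(2\lambda_j)+O(\lambda_j^{-2}))M_j+\chi_j\le M_j$. We can therefore place the zones disjointly, in a way that depends only on $\tau$.

For $\tau\in\calT_j$ and $i\in[k]$ we define a \emph{standard set} $Z_j(\tau,i)\subseteq\Omega_j$. Put $Z_0(\tau,i)=\Omega_0$. Let $Z_{j+1}(\tau,i)$ be the union of the sets $\{\sigma\}\times Z_j(\tau',i')$, over all classes $\kappa=(\tau',\varphi)$ with $\tau_\kappa>0$ and $\varphi(i')=i$, and all slots $\sigma$ in the zone of $\kappa$.

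\begin{lemma}\label{lem:standard}
Let $C\in\calB_j$ have type $\tau$, and let $i_1\ne i_2$ be positions of $T(C)$. If $Z_j(\tau,i_1)$ meets $Z_j(\tau,i_2)$, then $T(C)_{i_1}$ and $T(C)_{i_2}$ are adjacent.
\end{lemma}
\begin{proof}
At level $0$ the two vertices are the ends of the edge $C$. At a higher level, the sets meet in the zone of a class $(\tau',\varphi)$, and $C$ contains a bridge $C'$ of this class. The two vertices have positions $\varphi^{-1}(i_1)$ and $\varphi^{-1}(i_2)$ in $T(C')$, and the corresponding standard sets meet. Apply induction to $C'$.
\end{proof}

\subsection{Laying out a tree}
Within a zone, the bridges will be arranged as the leaves of a tree of bounded depth. The next lemma turns this tree into nested intervals that are cheap to locate. Its parameters $\ell,\eta,N,\Delta$ are known to the decoder.

\begin{lemma}\label{lem:layout}
Let $\ell,\Delta\ge2$, $N\ge1$ and $1/\ell\le\eta\le1$. Consider a rooted tree of depth at most $k$ whose nodes have nonnegative masses with sum $m\le2^{\ell+1}$, every leaf having mass at least $1$. Each non-root node has a \emph{name} from a fixed set of size $2^{3\ell}$. Suppose that, whenever several siblings share a name, their subtrees have total mass at most $\Delta N$. Then each node $\nu$ can be given a half-open real interval $I(\nu)$ such that:
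\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item The length of $I(\nu)$ is at least the mass of $\nu$, and the children of $\nu$ get disjoint subintervals of $I(\nu)$. The root gets $[0,L)$ with $L\le(1+O(\eta))m$.
\item Given the names on the path from the root to a non-root node $\nu$, the numbers $\floor{x/N}$ and $\ceil{x/N}$ for both endpoints $x$ of $I(\nu)$ are described by $O(\log\ell+\log\Delta)$ bits.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\theta=1+\eta$. We first fix some hash tables, independently of the tree. For each integer $e\ge0$ with $\theta^e\le2^{\ell+2}$, let $p=\floor{\theta^{e+1}}$ and give every name a list of $g$ independent uniform elements of $[p]$. For $1\le i\le\theta^e$ we have $(i-1)/p\le1/\theta$. So the probability that some $i\le\theta^e$ names have all their lists inside a set of size $i-1$ is at most $\sum_{i\ge1}(2^{3\ell}p\,\theta^{-g})^i$. This is less than $1$ for some $g=O(\ell/\eta)$. Fix lists for which this does not happen. By Hall's theorem, any set of at most $\theta^e$ names can then choose distinct elements from their lists.

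We compute lengths $L(\nu)\ge1$ from the leaves up. The length of a leaf is its mass. At an inner node $\nu$, collect the children with a common name into a \emph{bundle}, and round the sum of their lengths up to a power $\theta^i$. The bundles with the same $i$ form a \emph{row}. Take the least $e\ge0$ such that the row has at most $\theta^e$ bundles, and give it $\floor{\theta^{e+1}}$ consecutive \emph{places} of length $\theta^i$. Use the lists to put its bundles in distinct places.

Let $E$ be the total length of the rows. Then $E$ is at most $\theta^3$ times the total length of the children. Let $L(\nu)$ be the larger of $\theta E$ and the mass of $\nu$. By induction $L(\nu)$ is at most $\theta^{4k}$ times the mass of the subtree of $\nu$. In particular, the number of rows is at most some fixed $r=O(\ell/\eta)$. Let $\delta$ be the largest power of two, possibly with negative exponent, that is at most $\eta E/r$. Place the rows one after another, starting each at a multiple of $\delta$. They fit in length $E+r\delta\le L(\nu)$.

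Now assign intervals from the root down, measuring the rows of $\nu$ from the left endpoint of $I(\nu)$. A child that is alone in its bundle gets the whole place. Children that share a bundle get consecutive intervals of their own lengths inside its place. This gives (L1).

Given the left endpoint of $I(\nu)$ and the name of a child, the child's place is determined by $\log\delta$, the start of its row divided by $\delta$, the exponents $i$ and $e$, and an index into a list. These integers have absolute value $\ell^{O(1)}$. We can thus follow the path from the root with $O(\log\ell)$ bits per step, until it ends or enters a shared bundle. In the latter case we know an interval of length $O(\Delta N)$ containing both required endpoints, and $O(\log\Delta)$ more bits suffice.
\end{proof}

\subsection{Slot assignment}
The contents of a slot will be an object of the following kind.

\begin{definition}\label{def:piece}
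A \emph{level-$j$ piece} is a nonempty set $P$ of level-$j$ bridges of one type, together with a set of positions $i$ for each of which $T(C)_i$ is defined and is the same vertex for all $C\in P$. These vertices are the \emph{terminals} of $P$. The other vertices of $V(P)=\bigcup_{C\in P}V(C)$ are \emph{free} in $P$. For $j\ge1$, let $X(P)\subseteq X_{j-1}$ consist of the level-$(j-1)$ bridges contained in members of $P$ and the free vertices that lie in $S_{j-1}$. We require one of the following:
\begin{itemize}
\item $P$ is \emph{special}: it consists of one special bridge $C$, and all vertices of $\up(C)$ are terminals.
\item $P$ is \emph{ordinary}: all its bridges are ordinary, $m_j(P)\le(1+1/\lambda_j)N_j$, and $f_{j-1}(X(P))\le(3k+2)N_j$.
\end{itemize}
\end{definition}

By Lemma~\ref{lem:mass}, $\calB_J$ is an ordinary level-$J$ piece with no terminals. Indeed, for its bridge $C$ we have $X(\calB_J)=Y(C)$ and $f_{J-1}(Y(C))\le m_J(C)\le3n\le N_J$. For $j=J-1,\dots,0$ we now split each level-$(j+1)$ piece into level-$j$ pieces, its \emph{subpieces}.

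\paragraph{Addresses}
For each level-$(j+2)$ piece, apply Lemma~\ref{lem:address} once to $(X_j,R_j)$, with the budgets $a_j$ and $\Lambda=\Lambda_j$. The groups are the sets $X(Q)$ for its ordinary subpieces $Q$. When $j=J-1$, apply the lemma with the single group $X(\calB_J)$.

The hypotheses hold. First, $\bar w_j(X(Q))\le\Theta_j^2f_j(X(Q))\le\Lambda_jN_{j+1}$. Second, a vertex of $S_{j+1}$ lies in $O(\lambda_{j+1})\le\Lambda_j$ groups, by Lemma~\ref{lem:split} below for the preceding step. Any other element lies in at most one group.

We write $\Gamma_j=2^{O(\lambda_j^5)}$ for the bound in (A1), and $\key_j(u)$ for $\key(u,\ell_j)$. Thus \emph{all ordinary subpieces of one piece use the same addresses and the same keys}. By (A2), $\key_j(u)$ is described by
\begin{equation}\label{eq:key}
\ell_{j+1}-\max\{\ell_j,\alpha_j(u)\}+O\bigl(\lambda_j^2+\alpha_j(u)/\lambda_j^3\bigr)\quad\text{bits.}
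\end{equation}

\paragraph{Trees}
Fix a level-$(j+1)$ piece $Q$ of type $\tau$. The \emph{word} of a level-$j$ bridge $C$ in $Q$ lists in order the vertices of $\up(C)$ that are free in $Q$, followed by $C$ itself. For each class $\kappa$ with $\tau_\kappa>0$, form the tree whose nodes are the prefixes of the words of the bridges of class $\kappa$. It has depth at most $k$, and its leaves correspond to these bridges. The root has mass $0$, and a node with last letter $z$ has mass $m_j(z)$.

By~\eqref{eq:reach} and the inclusion $\up(C)\subseteq R_j(C)$, a node with last letter $z$ is a subset of $R_j(z)$ listed in order. So $z$ is the last letter of at most $2^c$ nodes of the tree. It also follows that the subtree of a node with last letter $y$ has mass at most
\begin{equation}\label{eq:subtree}
2^c\sum_{z:\,y\in R_j(z)}m_j(z)\le2^cw_j(y).
\end{equation}
We apply Lemma~\ref{lem:layout} to each tree, with $\ell=\ell_{j+1}$, $N=N_j$ and $\eta=\lambda_j^{-2}$, as follows.

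If $Q$ is special, the tree has mass $O(s_{j+1}N_j)\le N_{j+1}/\lambda_j^4$. We give all nodes the same name and take $\Delta=O(s_{j+1})$.

If $Q$ is ordinary, then
\[
\sum_{C\in Q}\mu(C)\le\frac{1+1/\lambda_{j+1}}{1+1/\lambda_j}N_{j+1}\le\Bigl(1-\frac3{4\lambda_j}\Bigr)N_{j+1}.
\]
All bridges of $Q$ have type $\tau$, so the leaves of the tree carry at most a $\tau_\kappa/\lambda_j^3$ fraction of this mass. The inner nodes carry at most $2^cf_j(X(Q))/\lambda_j^4=O(N_{j+1}/\lambda_j^4)$. Give the elements of $X(Q)$ with a common address distinct numbers in $[2\Gamma_j]$, and name a node with last letter $y$ by
\begin{itemize}
\item the address and the number of $y$, if $h_j(y)>\ell_j$;
\item the first $\ell_{j+1}-\ell_j$ bits of the address of $y$, otherwise.
\end{itemize}
The two kinds of names are kept distinct, and there are at most $2^{3\ell_{j+1}}$ possible names. Siblings have different last letters, so they can share only names of the second kind. For these letters $w_j=\bar w_j$. By~\eqref{eq:subtree} and (A1) we can therefore take $\Delta=2^c\Gamma_j$.

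In both cases (L1) shows that the interval of the root has length at most $N_j$ times the number~\eqref{eq:zone}. Identify slot $\sigma$ with $[\sigma N_j,(\sigma+1)N_j)$, and translate the intervals of the tree so that the root starts where the zone of $\kappa$ starts. They then lie within this zone.

\paragraph{Slots and owners}
The \emph{segment} of a level-$j$ bridge $C$ is the initial part of length $m_j(C)$ of the interval of its leaf. We put $C$ in the slot that contains the midpoint of its segment. A slot in the zone of $\kappa=(\tau',\varphi)$ has the following \emph{owners}, whether or not it holds any bridge.
\begin{enumerate}
\item A terminal of $Q$ at position $\varphi(i')$ owns the slot at position $i'$.
\item If the interval of an inner non-root node contains the slot, the last letter of that node owns it. Its position is the one it has in $T(C)$, for the bridges $C$ below the node.
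\end{enumerate}
The second position does not depend on $C$. Indeed, $T(C)_{i'}$ is a terminal of $Q$ exactly when $\varphi(i')$ is a terminal position of $Q$. Since $T(C)$ begins with $\up(C)$, the $p$th vertex of the word of $C$ has the $p$th of the remaining positions.

For a vertex $u\in S_j$ that is free in $Q$, we define the \emph{nodes of $u$}. Each level-$j$ bridge $C$ in $Q$ with $u\in V(C)$ contributes the prefix of its word ending in $u$ if $u\in\up(C)$, and its whole word otherwise. By~\eqref{eq:reach} these are subsets of $R_j(u)$. So $u$ has at most $2^c$ nodes in each tree, and $O(\lambda_j)$ in total.

\begin{lemma}\label{lem:split}
The bridges in a nonempty slot form a level-$j$ piece, with the owners of the slot as terminals. A terminal of $Q$ is free in none of these subpieces. Any other vertex of $S_j$ is free in $O(\lambda_j)$ of them, of which at most $c$ are special.
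\end{lemma}
\begin{proof}
Let $P$ be the set of bridges in the slot. They have one class, and hence one type. They lie below every node whose interval contains the slot. So an owner at position $i'$ equals $T(C)_{i'}$ for all $C\in P$. A terminal of $Q$ lies in $S_{j+1}$. If it is a vertex of some $C\in P$, it therefore occurs in $T(C)$ and owns the slot.

Suppose that $P$ contains a special bridge $C$. Its segment has length $2N_j$ and so contains the slot. Hence $P=\{C\}$, and all vertices of $\up(C)$ are owners.

Otherwise $j\ge1$, and the segments of the bridges in $P$ are disjoint, have length at most $N_j/\lambda_j$, and have their midpoints in the slot. So $m_j(P)\le(1+1/\lambda_j)N_j$. The sets $Y(C)$ for $C\in P$ have total $f_{j-1}$-load at most $m_j(P)\le2N_j$. Any other element $y$ of $X(P)$ is a free vertex in some $\up(C)$. It is thus the last letter of a node $\nu$ whose interval meets the slot, and
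\[
f_{j-1}(y)=m_j(y)\le\min\{N_j,|I(\nu)|\}.
\]
The intervals at one depth are disjoint, and at most two of them meet the slot without being contained in it. Each depth therefore contributes at most $3N_j$, giving $f_{j-1}(X(P))\le(3k+2)N_j$.

Finally, let $u\in S_j$ be free in $P$, and take $C\in P$ with $u\in V(C)$. If the corresponding node of $u$ is a leaf, it determines the slot. Otherwise its interval meets the slot without containing it, which leaves at most two possible slots. This gives the bound $O(\lambda_j)$. If $P$ is special, then $u\notin\up(C)$, so $C\in R_j(u)$ by~\eqref{eq:reach}.
\end{proof}

\subsection{Encoding of labels}
For each level-$j$ piece $P$ and $u\in V(P)$ we define a set $D_P(u)\subseteq\Omega_j$. At level $0$ it is $\Omega_0$. For a level-$(j+1)$ piece $Q$, let $D_Q(u)$ be the union over all slots $\sigma$ of $\{\sigma\}\times F_\sigma$, where
\[
F_\sigma=
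\begin{cases}
Z_j(\tau',i')&\text{if $u$ owns $\sigma$ at position $i'$, and $\sigma$ is in the zone of $(\tau',\varphi)$,}\\
D_P(u)&\text{if $\sigma$ holds a subpiece $P$ in which $u$ is free,}\\
\emptyset&\text{otherwise.}
\end{cases}
\]
We put $D(u)=D_{\calB_J}(u)$. The label of $u$ will specify this set.

Let $u\in S_j$ be free in $Q$. Its \emph{frame} in $Q$ records the slots that it owns, with their $\tau'$ and $i'$, and the slots of the subpieces in which it is free. The set $D_Q(u)$ is determined by the frame and by $O(\lambda_j)$ sets $D_P(u)$.

\begin{lemma}\label{lem:frame}
If $Q$ is ordinary, the frame is described by $\key_j(u)$ and $O(\lambda_j^6)$ further bits. If $Q$ is special, it is described by $O(\lambda_j\lambda_{j+1}^{19})$ bits.
\end{lemma}
\begin{proof}
The type of $Q$ takes $O(\lambda_j^2)$ bits and locates all zones. For each of the $O(\lambda_j)$ nodes of $u$ we store its class and the following information.

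If $Q$ is ordinary, we say which entries of the key are the letters of the node, and store their numbers. This takes $O(\log\Gamma_j)=O(\lambda_j^5)$ bits. Together with the key, it gives the names on the path to the node. If $Q$ is special, the names are already known. We then add the description from (L2), which has $O(\lambda_j^5)$ bits in the first case and $O(\log s_{j+1})$ bits in the second.

Let $[x,x')$ be the interval of the node. An inner node makes $u$ an owner of the slots $\ceil{x/N_j},\dots,\floor{x'/N_j}-1$. The only other slots that it can meet are $\floor{x/N_j}$ and $\floor{x'/N_j}$. The bridge of a leaf has mass at most $2N_j$, so it lies in slot $\floor{x/N_j}$ or the next one. Thus $O(1)$ more bits per node give the position of $u$ and the slots in which it is free.
\end{proof}

\begin{lemma}\label{lem:describe}
Let $j+1<J$, and let $u\in S_j$ be free in a level-$(j+1)$ piece $Q$. If $Q$ is ordinary, $D_Q(u)$ is described by $\key_j(u)$ and $\lambda_{j+1}$ further bits. If $Q$ is special, it is described by $O(\lambda_j\lambda_{j+1}^{19})$ bits. In both cases $\lambda_{j+1}^{21}$ bits suffice in total.
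\end{lemma}
\begin{proof}
Each required set $D_P(u)$ takes at most $\lambda_j^{21}$ bits. This is trivial for $j=0$, and otherwise follows by induction, since $S_j\subseteq S_{j-1}$. Together these sets take $O(\lambda_j^{22})\le\lambda_{j+1}/2$ bits. Add the frame from Lemma~\ref{lem:frame}. By~\eqref{eq:key} the key takes at most $2\ell_{j+1}=2\lambda_{j+1}^{20}$ bits, which gives the last claim.
\end{proof}

\paragraph{Label size}
We now use the fact that the subpieces of a piece share their keys.

\begin{lemma}\label{lem:size}
For $0<j<J$ and $u\in S_j\setminus S_{j+1}$, the set $D(u)$ is described, given $j$, by $\ell_J-\lambda_j^{18}$ bits.
\end{lemma}
\begin{proof}
At each level above $j$, the vertex $u$ belongs to exactly one bridge and is not a terminal. So it is free in a unique level-$(j+1)$ piece $Q$, and $D(u)$ is a translate of $D_Q(u)$ by a multiple of $N_{j+1}$. Put $\alpha=\alpha_{j-1}(u)$. We store the following.
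\begin{enumerate}
\item The translation. It takes $\ell_J-\ell_{j+1}$ bits.
\item The frame of $u$ in $Q$. It takes at most $\ell_{j+1}-\ell_j+O(\lambda_j^{17})$ bits. For special $Q$ this is immediate from Lemma~\ref{lem:frame}. For ordinary $Q$ we also use~\eqref{eq:key}, whose bound is largest when $\alpha_j(u)=\ell_j=\lambda_j^{20}$.
\item One copy of the key $\key_{j-1}(u)$ used by the ordinary subpieces of $Q$. By~\eqref{eq:key} and~\eqref{eq:budget} it takes at most $\ell_j-\alpha/2$ bits.
\item The sets $D_P(u)$ for the ordinary subpieces in which $u$ is free. Given the key, they take $O(\lambda_j^2)$ bits in total, by Lemmas~\ref{lem:split} and~\ref{lem:describe}.
\item The sets $D_P(u)$ for the at most $c$ special subpieces in which $u$ is free. If there are any, they take $O(\lambda_{j-1}\lambda_j^{19})$ bits, which is at most $\alpha/4$ by the second line of~\eqref{eq:budget}.
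\end{enumerate}
The total is at most $\ell_J-\alpha/4+O(\lambda_j^{17})$. By the first line of~\eqref{eq:budget} this is at most $\ell_J-\lambda_j^{18}$.
\end{proof}

For $u\in S_0\setminus S_1$, the set $D(u)$ is a translate of a subset of $\Omega_1$ by a multiple of $N_1$, and $N_1$ is bounded in terms of $t$. Let $\calD_n$ consist of all such translates in $\Omega_J$ and all sets with a description as in Lemma~\ref{lem:size}. This family depends only on $n$ and $t$, and
\begin{equation}\label{eq:count}
|\calD_n|\le N_J\Bigl(2^{N_1}+\sum_{j=1}^{J-1}2^{1-\lambda_j^{18}}\Bigr)=O(n).
\end{equation}
The label of $u$ is the index of $D(u)$ in $\calD_n$, padded to exactly $\log n+c_t$ bits for a constant $c_t$.

\subsection{Decoding}
The decoder reads $n$ from the length of the labels, looks up the two sets, and reports an edge if they meet. The next lemma, applied to $\calB_J$, shows that this is correct.

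\begin{lemma}\label{lem:correct}
Let $Q$ be a level-$j$ piece of type $\tau$, and let $u,v\in V(Q)$ be distinct.
\begin{enumerate}[label=(\alph*)]
\item If $u$ is a terminal at position $i$, then $D_Q(u)=Z_j(\tau,i)$.
\item If $uv$ is an edge of a bridge of $Q$, then $D_Q(u)$ meets $D_Q(v)$.
\item If $D_Q(u)$ meets $D_Q(v)$, then $uv\in E(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A level-$0$ piece is a single edge, and all three claims hold. Let $j\ge1$. A terminal of $Q$ is not a letter of any word and is free in no subpiece. It owns exactly the slots that occur in the definition of $Z_j(\tau,i)$, at the same positions. This proves (a).

By (a) at level $j-1$, in a slot holding a subpiece $P$ the set $D_Q(u)$ restricts to $D_P(u)$ if $u\in V(P)$, and is empty otherwise. Induction now gives (b). It also gives (c) when the sets meet in a nonempty slot.

Suppose that they meet in an empty slot, in the zone of $\kappa$. Then $u$ and $v$ both own this slot. The non-root nodes whose intervals contain it form a chain. Let $C$ be a bridge below all of them, or any bridge of class $\kappa$ in $Q$ if the chain is empty; one exists because $\tau_\kappa>0$. Both $u$ and $v$ occur in $T(C)$, at the positions at which they own the slot. Lemma~\ref{lem:standard} shows that they are adjacent.
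\end{proof}

To deduce Theorem~\ref{thm:main}, let $G_0$ be a graph with $n_0$ vertices and no $K_t$ minor. Form $G$ by attaching a new leaf $u'$ to each vertex $u$. Then $G$ has no $K_t$ minor, no isolated vertices and at most $(d+1)n_0$ edges, so we can take $n=O(n_0)$, depending only on $n_0$ and $t$. For distinct $u,v\in V(G_0)$, the set $D(u')$ meets $D(u)$ but not $D(v)$, and hence $D(u)\ne D(v)$. Thus $G_0$ is an induced subgraph of the intersection graph of $\calD_n$, which has $O(n_0)$ vertices by~\eqref{eq:count}.

\section{Proof of the weight lemma}\label{sec:weights}
It remains to prove Lemma~\ref{lem:weights}. We need a separator bound that depends on the largest weight of a vertex and not on the size of the graph.

\subsection{Weighted separators}
\begin{lemma}\label{lem:wsep}
For every $b$ there is a $b'$ with the following property. Let $H$ be a $b$-sparse graph with vertex weights $1\le w(y)\le U$, and let $q\ge2$ be an integer. There is a set $S$ with $w(S)\le w(V(H))/q$ such that every component of $H-S$ has weight at most $(q\log(2U))^{b'}U$.
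\end{lemma}
\begin{proof}
We first describe one cut, following~\cite{PRS}. Consider an induced subgraph of weight $W>1$ and an integer $g\ge1$, and put $r=2g\ceil{\log W}$. We claim that deleting vertices of total weight at most
\begin{equation}\label{eq:cut}
W/g+U(r+2)^{2b+1}
\end{equation}
leaves components of weight at most $5W/6$.

Maintain a partition of the vertices into an active set $A$, a finished set $F$, a deleted set $S'$, and the branch sets of a depth-$r$ clique minor. Initially all vertices are active. While $w(A)>2W/3$, perform the first applicable step.
\begin{enumerate}
\item If a branch set has no neighbor in $A$, move it to $F$.
\item If a nonempty $B\subseteq A$ has $w(B)\le w(A)/2$, and its neighbors in $A\setminus B$ have weight at most $w(B)/g$, move $B$ to $F$ and these neighbors to $S'$.
\item Otherwise, the weight of a ball in $H[A]$ grows by a factor of at least $1+1/g$ with each unit of radius until it exceeds $w(A)/2$. So $H[A]$ has diameter at most $r$. Choose a vertex of $A$ and join it, by shortest paths in $H[A]$, to a neighbor of each branch set. Remove this vertex and these paths from $A$, and make them a new branch set.
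\end{enumerate}
Each step shrinks $A$ or removes a branch set, so the process ends. There is never an edge between $A$ and $F$, and $w(S')\le W/g$. There are always fewer than $p=(r+2)^b$ branch sets, each with at most $pr+1$ vertices. Before the last step the inactive vertices have weight less than $W/3$, so at the end $w(F)\le W/3+W/2$. Deleting $S'$ and the branch sets proves the claim.

Put $x=q\log(2U)\ge2$ and $W_0=x^{b'}U$. Repeatedly cut any component whose weight $W$ exceeds $W_0$. If $(6/5)^{i-1}W_0<W\le(6/5)^iW_0$, use $g=4qi^2$; then $r+2=O(b'i^3x^2)$. For each $i\ge1$, a vertex lies in at most one component that is cut with this value of $i$. By~\eqref{eq:cut}, the fraction of the weight that is deleted is at most
\[
\sum_{i\ge1}\frac1{4qi^2}+x^{-b'}\sum_{i\ge1}(5/6)^{i-1}\,O(b'i^3x^2)^{2b+1}
\le\frac1{2q}+O\bigl((b')^{2b+1}\bigr)x^{4b+2-b'},
\]
with hidden constants depending only on $b$. Since $x\ge q\ge2$, this is at most $1/q$ for large $b'$.
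\end{proof}

\subsection{Raising the budgets}
A cut at one scale raises weights, which may force new cuts at every other scale. A potential function shows that this feedback is small.

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Put $q=2c\Lambda(\ell+c+1)$ and $\gamma=(q(\ell+1))^{b'}=\Lambda^{O(1)}$. Start with $a=a^\circ$, and let each $\Pi_h$ have at most one part. Budgets and weights will only increase. Whenever the height of an element becomes at least $h$, we remove it from its part of $\Pi_h$. Perform the following operations for as long as possible.
\begin{description}
\item[Split.] Take a part $A\in\Pi_h$ with $w(A)>2\gamma2^h$. Lemma~\ref{lem:wsep}, applied to $H[A]$ with $U=2^h$, gives a set $S$ with $w(S)\le w(A)/q$. Replace $A$ by the components of $H[A]-S$ and the singletons of $S$, all of which have weight at most $\gamma2^h$. Then multiply $a(z)$ by $\Lambda$ for every $z$ such that $R(z)$ meets $S$.
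\item[Alarm.] Take an unused alarm with $w(Y_i)>2^\ell$. Mark it as used, and add $\omega$ to $a(z)$ for every $z\in V_i$.
\end{description}
Each alarm is used at most once. Each split reduces the total number of pairs of elements that share a part, and this number never increases. So the process ends, and then (W2) and (W4) hold.

If a split does not multiply $a(z)$, then $R(z)\cap A$ is a clique of $H[A]-S$ and stays in one part. Thus $a(z)$ has been multiplied by $\Lambda$ at least once for each $h$ such that $R(z)$ meets several parts of $\Pi_h$. As $a^\circ\ge1$, this proves (W3).

For (W1), consider
\[
\Phi=w(X)+\sum_{h=1}^{\ell}\ \sum_{A\in\Pi_h}\max\{0,\,w(A)-\gamma2^h\}+\sum_{i\text{ unused}}w(Y_i).
\]
Increasing the budgets by a total of $\delta$ increases $w(X)$ by at most $c\delta$, and so increases $\Phi$ by at most $c(\ell+c+1)\delta$. Removing elements from parts does not increase $\Phi$.

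In a split, replacing $A$ lowers $\Phi$ by $w(A)-\gamma2^h\ge w(A)/2$. The budgets that are then multiplied have sum at most $w(S)$, by the definition of $w$. Multiplying them raises $\Phi$ by at most
\[
c(\ell+c+1)\Lambda\,w(A)/q=w(A)/2.
\]
Marking an alarm lowers $\Phi$ by more than $2^\ell$, and the additions raise it by at most $c(\ell+c+1)\omega|V_i|\le2^\ell$. Hence $\Phi$ never increases. Initially it is at most $c(\ell+c+1)a^\circ(X)$, and at the end it is at least $w(X)$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:sep}. We do not know whether $\log n+O(1)$ bits suffice for all the families in Theorem~\ref{thm:sep}. The argument of Section~\ref{sec:optimal} needs the sets $R_j(z)$ to stay bounded when arbitrarily large bridges are contracted, and small separators alone do not guarantee this.

\begin{thebibliography}{99}
\small
\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.

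\bibitem{ADK} S.~Alstrup, S.~Dahlgaard and M.~B.~T. Knudsen. Optimal induced universal graphs and adjacency labeling for trees. \emph{J. ACM} 64, 2017. arXiv:1504.02306.

\bibitem{AR02} S.~Alstrup and T.~Rauhe. Small induced-universal graphs and compact implicit graph representations. In \emph{FOCS}, 2002.

\bibitem{BF} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3, 1981.

\bibitem{BGP} M.~Bonamy, C.~Gavoille and M.~Pilipczuk. Shorter labeling schemes for planar graphs. In \emph{SODA}, 2020.

\bibitem{Capalbo} M.~Capalbo. Small universal graphs for bounded-degree planar graphs. \emph{Combinatorica} 22, 2002.

\bibitem{Chung90} F.~R.~K. Chung. Universal graphs and induced-universal graphs. \emph{J. Graph Theory} 14, 1990.

\bibitem{DEGJMM} V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek and P.~Morin. Adjacency labelling for planar graphs (and beyond). \emph{J. ACM} 68, 2021.

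\bibitem{DGJMMW} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin and D.~R. Wood. Adjacency labelling for proper minor-closed graph classes. arXiv:2605.06616, 2026.

\bibitem{DGJMMW2} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin and D.~R. Wood. You can have it all: Small sparse induced-universal graphs for minor-closed classes. arXiv:2611.14194, 2026.

\bibitem{Dvo1} Z.~Dvo\v r\'ak. On classes of graphs with strongly sublinear separators. arXiv:1710.03117, 2017.

\bibitem{Dvo2} Z.~Dvo\v r\'ak. On weighted sublinear separators. arXiv:2007.11853, 2020.

\bibitem{DN} Z.~Dvo\v r\'ak and S.~Norin. Strongly sublinear separators and polynomial expansion. \emph{SIAM J. Discrete Math.} 30, 2016.

\bibitem{Elias} P.~Elias. Universal codeword sets and representations of the integers. \emph{IEEE Trans. Inform. Theory} 21, 1975.

\bibitem{FPSS} D.~Fotakis, R.~Pagh, P.~Sanders and P.~Spirakis. Space efficient hash tables with worst case constant access time. \emph{Theory Comput. Syst.} 38, 2005.

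\bibitem{GJ25} C.~Gavoille and A.~Jacques. Lower bounds for induced-universal graphs. arXiv:2508.11585, 2025.

\bibitem{GL07} C.~Gavoille and A.~Labourel. Shorter implicit representation for planar graphs and bounded treewidth graphs. In \emph{ESA}, 2007.

\bibitem{GJ22} P.~Gawrychowski and W.~Janczewski. Simpler adjacency labeling for planar graphs with B-trees. In \emph{SOSA}, 2022.

\bibitem{HOQRS} J.~van den Heuvel, P.~Ossona de Mendez, D.~Quiroz, R.~Rabinovich and S.~Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor. \emph{European J. Combin.} 66, 2017.

\bibitem{KNR92} S.~Kannan, M.~Naor and S.~Rudich. Implicit representation of graphs. \emph{SIAM J. Discrete Math.} 5, 1992.

\bibitem{Mader} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.} 174, 1967.

\bibitem{PRS} S.~Plotkin, S.~Rao and W.~D. Smith. Shallow excluded minors and improved graph decompositions. In \emph{SODA}, 1994.

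\bibitem{RotTW} N.~Rotbart. Adjacency labeling schemes of size $\log n+O(\log\log^*n)$ for graphs of bounded treewidth. arXiv:2611.03620, 2026.

\bibitem{RotB} N.~Rotbart. Tight B-trees for adjacency labeling. arXiv:2611.11444, 2026.
\end{thebibliography}

\end{document}
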